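\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\title[Zero-cycles over global function fields]{Zero-cycles on geometrically rational varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ob}{ob}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MX}{\mathcal{X}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

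\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove Conjecture (E) on zero-cycles, including its $p$-primary part, for smooth projective varieties of any dimension over a global function field that become retract rational over the separable closure. If the Brauer--Manin set of such a variety is non-empty, then it has rational points over every constant field extension of large degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Brauer group is expected to account for all local-global relations among zero-cycles. More precisely, Conjecture (E), which goes back to Colliot-Th\'el\`ene--Sansuc \cite{CTS81} and Kato--Saito \cite{KS86} (cf.\ \cite{Wit12}), predicts that the complex
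\begin{equation}\label{e-E}
\varprojlim_n \CH_0(X)/n \to \prod_v \varprojlim_n \CH_0(X_{K_v})/n \to \Hom(\Br X, \Q/\Z)
\end{equation}
is exact for every smooth projective variety $X$ over a global field $K$. When $K$ has characteristic $p>0$, Tian proved its prime-to-$p$ part for geometrically rational surfaces \cite[Theorem 1.4]{Tia25}. In this article, we prove the whole statement in every dimension for varieties that are rational, or merely retract rational, over the separable closure $K^s$.

\begin{thm}[Theorem \ref{t-cycles}, Corollary \ref{c-E}]\label{intro-cycles}
Let $K$ be a global function field. Let $X$ be a smooth projective variety over $K$ such that $X_{K^s}$ is retract rational. If $(z_v) \in \prod_v \CH_0(X_{K_v})$ is orthogonal to $\Br X$, then there is a zero-cycle on $X$ that is rationally equivalent to $z_v$ on $X_{K_v}$ for every place $v$. Moreover, (\ref{e-E}) is exact.
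\end{thm}

We deduce this from the following result on rational points.

\begin{thm}[Theorem \ref{t-points}]\label{intro-points}
Let $K$ and $X$ be as above, and let $K_r$ be the constant field extension of $K$ of degree $r$. Let $(z_v) \in \prod_v X(K_v)$ be orthogonal to $\Br X$. Then $X(K_r) \neq \emptyset$ for all $r \gg 0$. The points can be chosen to approximate $(z_v)$, to a precision fixed in advance, at all places lying over a given finite set.
\end{thm}

Both theorems apply to all geometrically rational surfaces, since these are rational over $K^s$ \cite{Coo88}. Resolution of singularities is used only for surfaces. We do not prove that $X(K) \neq \emptyset$ in Theorem \ref{intro-points}.

\subsection{Overview of proofs and contents}

Write $K = \F(B)$, where $B$ is a curve over a finite field $\F$, and set $k := \overline{\F}$. Let $D \subset B$ be a large finite set of places. We use a smooth model $\MX \to B$ whose sections are the points of $X$ that are close to $z_v$ for all $v \in D$. By the Lang--Weil estimate, it is enough to find an irreducible component of the space of sections of $\MX_k$ that is stable under Frobenius. This is achieved through the following three statements.
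\begin{enumerate}
\item[(I)] Sections exist over $k$. Any two that are sufficiently close to the $z_v$ are joined by a connected family of rational sections without base points over $D$.
\item[(II)] After attaching rational curves in fibres, the components containing two such sections differ by an element of the lattice $N$ dual to $\Pic X_{K^s}$.
\item[(III)] For a section and its Frobenius conjugate, this element vanishes in the Galois coinvariants of $N$.
\end{enumerate}

In Section \ref{s-approx}, we prove an approximation result for rational sections whose parameters lie in a complete local ring.

In Section \ref{s-conn}, we prove (I). Both assertions are easy on a cover of $B_k$ over which $X$ is retract rational, because we can interpolate linearly. We put this cover in a pencil that also contains a disjoint union of copies of $B_k$. We pass to the generic member and then specialise to the split member. The difficulty is that the conditions at $D$ are destroyed by this specialisation. However, near the split member, the pencil is formally constant along $D$. Hence the local behaviour of a degenerating family can be transplanted to the constant curve, where Section \ref{s-approx} makes it global again.

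In Section \ref{s-comp}, we prove (II). The point is that a sufficiently positive rational curve on a retract rational variety is determined by its numerical class, up to deformation and up to attaching standard curves. In Section \ref{s-main}, we prove (III), which is where the Brauer group enters, and we deduce the main theorems.

\begin{rem}
A weaker form of Conjecture (E) asks only to match the classes of the $z_v$ in \'etale cohomology with $\ell$-primary coefficients for $\ell \neq p$ \cite[Conjecture 2.2]{CT99}. It follows from the integral Tate conjecture for one-cycles on a smooth projective model. This is the approach of Parimala--Suresh \cite{PS16} for conic bundles, of Tian \cite{Tia25} for rational surfaces, and recently of Tian--Xu \cite{TX26} for rationally connected varieties, a wider class than ours. To pass from that form to rational equivalence, one needs the local cycle class maps to be injective (cf.\ \cite[Subsection 1.1]{Tia25}). Our proof uses neither a smooth projective model nor this injectivity. To our knowledge, Theorem \ref{intro-points} and the statement on rational equivalence in dimension at least three are new, and the $p$-primary part has not appeared in the literature even for surfaces.

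Degenerating a branched cover to a split one is the method of Graber--Harris--Starr \cite{GHS03} and de Jong--Starr \cite{dJS03}. Proposition \ref{p-approx} is a patching argument in the spirit of \cite{HHK09} and \cite{RS09}. The existence statement in (I) is a case of weak approximation over $k(B)$, for which we claim no novelty: see \cite{Wu26} in characteristic zero, and \cite{CaT26} for the announcement of a proof by Starr and Tian for separably rationally connected varieties. Galois-stable components are obtained by attaching rational curves in \cite{dJHS11}, \cite{Tia17}, and \cite{KT25}. The passage from points over extensions to zero-cycles follows Liang \cite{Lia13}.
\end{rem}

\section{Preliminaries}

\subsection{Notation}\label{ss-nota}

\begin{enumerate}
\item Varieties are separated, of finite type, geometrically integral, and of positive dimension. For a projective variety $X$ over $K$, we set $\Br_1 X := \ker(\Br X \to \Br X_{K^s})$, and $A_0(X)$ is the degree zero part of $\CH_0(X)$.
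\item A morphism $R : \P^1 \to X$ to a smooth variety is {\em free} (resp.\ {\em very free}, resp.\ {\em good}) if every summand of $R^*T_X$ has degree $\geq 0$ (resp.\ $\geq 1$, resp.\ $\geq 2$). For deformations and smoothings of such curves, we refer to \cite[II.3, II.7]{Kol96}.
\item A {\em chart} of a scheme $Y$ over a ring consists of open subschemes $Y^{\circ} \subset Y$ and $W \subset \A^M$, together with morphisms $a : Y^{\circ} \to W$ and $\rho : W \to Y^{\circ}$ such that $\rho \circ a = {\rm id}$. We call $Y^{\circ}$ its {\em domain}. An open subscheme of a domain is again a domain. A variety is {\em retract rational} if it has a non-empty chart.
\item\label{n-ift} For a projective variety over a complete valued field, distances between points with values in valued extensions are measured in the ambient projective space. We use the implicit function theorem in the following form. Let $X' \to X$ be smooth and let $z$ be the image of a rational point of $X'$. Then there is $\epsilon>0$ such that every point of $X$ over any complete valued extension, at distance $<\epsilon$ from $z$, lifts to $X'$.
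\end{enumerate}

\subsection{Charts}

\begin{thm}[Banecki \cite{Ban24}]\label{t-Ban}
Let $X$ be a smooth retract rational variety over an infinite field. Then every rational point of $X$ lies in the domain of a chart.
\end{thm}

\begin{dfn}\label{d-standard}
Let $X$ be a smooth projective variety over an algebraically closed field, equipped with a chart $(X^{\circ}, W, a, \rho)$. Let $Z$ be the indeterminacy locus of $\rho : \P^M \dashrightarrow X$, which has codimension $\geq 2$. A {\em standard curve} at $x \in X^{\circ}$ is the restriction of $\rho$ to a line that passes through $a(x)$ and avoids $Z$.
\end{dfn}

The differential of $\rho$ is surjective at $a(x)$. Hence standard curves are very free, and their tangent vectors at $x$ span $T_xX$.

\begin{lem}\label{l-basic}
Let $X$ be a smooth projective variety over a field $K$ such that $X_{K^s}$ is retract rational. Then the following hold.
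\begin{enumerate}
\item $X$ is separably rationally connected, and $\Pic X_{K^s} = \Pic X_{\overline K}$ is finitely generated.
\item There are a finite Galois extension $K'/K$ and a dense open subset $X^{\circ} \subset X$ such that $X^{\circ}_{K'}$ is the domain of a chart and $\Gal(K^s/K')$ acts trivially on $\Pic X_{K^s}$.
\item $A_0(X_E)$ is killed by $[K':K]$ for every field extension $E/K$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $X_{\overline K}$ carries a very free curve, we have $H^1(X, \MO_X)=0$ \cite{Gou14}. Thus the Picard scheme is \'etale, which implies (1). For (2), intersect the Galois conjugates of the domain of a chart. Since $A_0$ vanishes for a smooth projective retract rational variety \cite[Lemme 1.5]{CTP16}, (3) follows by taking norms.
\end{proof}

\subsection{Thin models}

\begin{lem}\label{l-thin}
Let $B$ be a smooth curve over a field, with function field $K$. Let $D \subset B$ be a non-empty finite set, $O$ its semi-local ring, and $t \in O$ a uniformiser at each $v \in D$. Let $X \subset \P^m_K$ be a smooth variety and let $z_v \in (X \cap \A^m)(K_v)$ for $v \in D$. For $\nu \gg 0$, take $c \in K^m$ with $c \equiv z_v \bmod t^{\nu}$ for all $v \in D$, and replace the coordinates $x$ of $\A^m$ by $y := (x-c)/t^{\nu}$. Then the closure $\MX_O$ of $X \cap \A^m$ in $\Spec O[y]$ is smooth over $O$, and its fibres over $D$ are affine spaces.
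\end{lem}

We call $\MX_O$ the {\em thin model} of order $\nu$. Its points over a valuation ring dominating $\widehat O_v$ are the points of $X$ congruent to $z_v$ modulo $t^{\nu}$.

\begin{proof}
We may work over $\widehat O_v$ and assume that $c = z_v = 0$. After a linear change of coordinates over $\widehat O_v$, we have $x = (x', x'')$ and $X$ is defined by $x'' = P(x)$ on a neighbourhood $\{e(x) \neq 0\}$ of the origin, where $P \in (x)^2$ and $e(0)=1$. For $\nu \gg 0$, we have $t^{-\nu}P(t^{\nu}y) \equiv 0$ and $e(t^{\nu}y) \equiv 1$ modulo $t$. Hence $\MX_O$ is defined near its special fibre by $y'' = t^{-\nu}P(t^{\nu}y)$.
\end{proof}

\section{Approximation with parameters}\label{s-approx}

In this section, we show that a deformation of a rational section can be prescribed, approximately, at finitely many places (Proposition \ref{p-approx}).

\begin{nota}\label{n-test}
Let $k$ be an algebraically closed field, $B$ a smooth projective curve over $k$, and $L := k(B)$. Let $D$, $O$, and $t$ be as in Lemma \ref{l-thin}.
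\begin{enumerate}
\item A {\em test ring} is a complete noetherian local $k$-algebra $(\Lambda, \m)$ whose residue field $\Omega$ is algebraically closed.
\item $Q = Q(\Lambda)$ is the local ring of $B_{\Lambda}$ at the generic point of $B_{\Omega}$.
\item For a closed point $c \in B_{\Omega}$, we let $R_c \simeq \Lambda[[t_c]]$ be the completed local ring of $B_{\Lambda}$ at $c$, and $Q_c = Q_c(\Lambda)$ its localisation at $\m R_c$.
\item $\widehat Q$ and $\widehat Q_c$ are the $\m$-adic completions.
\end{enumerate}
The rings $Q$ and $Q_c$ are flat over $\Lambda$, and their formation commutes with quotients of $\Lambda$. By Weierstrass preparation, each $q \in R_c \setminus \m R_c$ defines a relative Cartier divisor on $B_{\Lambda}$.

Let $Y \subset \A^m_Q$ be a closed subscheme smooth over $Q$, and fix $\overline s \in Y(\Omega(B))$. We split the coordinates as $(x, y)$, where $x = (x_1, \dots, x_n)$, so that $Y$ is defined near $\overline s$ by $m-n$ equations $g=0$ with $J := \det(\partial g/\partial y)$ invertible at $\overline s$. By Hensel's lemma, a lift of $\overline s$ to $Y(\widehat Q)$ or to $Y(\widehat Q_c)$ is the same as a lift of $x(\overline s)$.
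\end{nota}

\begin{lem}\label{l-implicit}
Let $s \in Y(Q_c)$ be a lift of $\overline s$. Then there are $q \in R_c \setminus \m R_c$ and $\gamma \in R_c[[\xi_1, \dots, \xi_n]]^m$ such that
\[
\gamma(0)=0, \qquad x(\gamma) = q\xi, \qquad g(s+\gamma)=0.
\]
If the coordinates of $s$ and the coefficients of $g$ lie in $R_c$ and $J(s) \in R_c^{\times}$, then we may take $q=1$.
\end{lem}

\begin{proof}
The equation $g(s + (u, w))=0$ is equivalent to $w = P(u, w)$, where $P$ is polynomial, has no constant term, and has no term linear in $w$ alone. Its coefficients lie in $q_0^{-1}R_c$ for some $q_0 \in R_c \setminus \m R_c$. Substitute $u = q_0^2\xi$ and $w = q_0\eta$. The equation $\eta = q_0^{-1}P(q_0^2\xi, q_0\eta)$ has coefficients in $R_c$, and iteration solves it in $R_c[[\xi]]$. Set $q := q_0^2$.
\end{proof}

\begin{dfn}
Let $\lambda \in \m$ and $v \in D$. We say that $s \in Y(Q)$ is {\em $\lambda$-close} to $s_v \in Y(Q_v)$ if there is $\delta(\tau) \in \tau R_v[[\tau]]^m$ such that
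\[
s_v + \delta(\tau) \in Y(Q_v(\Lambda[[\tau]])) \qquad \text{and} \qquad s = s_v + \delta(\lambda).
\]
\end{dfn}

\begin{prop}\label{p-approx}
Let $\lambda \in \m$ and let $s_0 \in Y(Q/\lambda)$ be a lift of $\overline s$. For each $v \in D$, let $s_v \in Y(Q_v)$ be a lift of $s_0$. Assume the following.
\begin{enumerate}
\item[$(*)$] For every closed point $c \in B_{\Omega} \setminus D$, the $Q_c$-scheme $Y_{Q_c}$ has a chart whose domain contains $\overline s$.
\end{enumerate}
Then $s_0$ has a lift $s \in Y(Q)$ that is $\lambda$-close to $s_v$ for all $v \in D$.
\end{prop}

\begin{proof}
We first choose local lifts at all closed points. Take $(x_0, y_0) \in Q^m$ lifting $s_0$. For almost all $c$, this vector and the coefficients of $g$ lie in $R_c$, the element $J(x_0, y_0)$ is a unit of $R_c$, and $g(x_0, y_0) \in \lambda R_c^{m-n}$. For these $c$, Hensel's lemma gives a lift $s_c = (x_0, y_c) \in R_c^m$ of $s_0$. At each remaining $c \notin D$, we lift $a(s_0)$ to $\alpha_c \in W(Q_c)$ by using $(*)$, and we set $s_c := \rho(\alpha_c)$. We include among the remaining points a fixed $k$-point $b \in B \setminus D$.

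Lemma \ref{l-implicit} provides $q_c$ and $\gamma_c$. Write $x(s_c) = x_0 + \lambda \omega_c$ with $\omega_c \in Q_c^n$. For almost all $c$, we take $q_c=1$ and $\omega_c=0$. Since $(B \setminus b)_{\Lambda}$ is affine, there is $\omega \in Q^n$ such that $\omega - \omega_c \in q_cR_c^n$ for all $c \neq b$. Let $E$ be the relative Cartier divisor defined by the $q_c$ for $c \neq b$, and set
\[
G := \varprojlim_j H^0((B \setminus b)_{\Lambda/\m^j}, \MO(-E))^n \subset \widehat Q^n.
\]
For $\xi \in G$, let $s(\xi) \in Y(\widehat Q)$ be the lift of $\overline s$ with $x = x_0 + \lambda(\omega + \xi)$. By the uniqueness of lifts, $s(\xi)$ reduces to $s_0$ modulo $\lambda$, and
\begin{equation}\label{e-local}
s(\xi) = s_c + \gamma_c(\lambda \xi_c), \qquad \xi_c := (\omega - \omega_c + \xi)/q_c \in R_c^n \qquad (c \neq b).
\end{equation}

We now choose $\xi$ such that $s(\xi) \in Y(Q_b)$. For $\eta \in \widehat Q_b^M$, Taylor expansion gives
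\[
x(\rho(\alpha_b + \lambda\eta)) = x_0 + \lambda \Phi(\eta), \qquad \Phi(\eta) = \omega_b + A\eta + \lambda\Psi(\eta),
\]
where $A$ is a matrix over $Q_b$ and $\Psi$ is a power series whose coefficients tend to zero $\lambda$-adically. Since $\rho \circ a = {\rm id}$, the matrix $A$ has rank $n$ modulo $\m$. We have $H^1(B_{\Omega}, \MO(eb - E))=0$ for $e \gg 0$. Hence, for $e \gg 0$, the map
\[
G \oplus t_b^{-e}R_b^M \to \widehat Q_b^n/\m\widehat Q_b^n = \Omega((t_b))^n, \qquad (\xi, \eta) \mapsto A\eta - \xi
\]
is surjective. Therefore, if $\Phi(\eta) \equiv \omega + \xi$ holds modulo $\m^j$, then we can make it hold modulo $\m^{j+1}$ by changing $(\xi, \eta)$ by an element of $\m^j(G \oplus t_b^{-e}R_b^M)$. In the limit, we get $\Phi(\eta) = \omega + \xi$ with $\xi \in G$ and $\eta \in t_b^{-e}R_b^M$. Then $s := s(\xi)$ is equal to $\rho(\alpha_b + \lambda\eta) \in Y(Q_b)$.

The coordinates of $s$ lie in $Q_c$ for all $c$, and in $R_c$ for almost all $c$. Thus they are formal sections of $\MO(E')$ for some relative Cartier divisor $E'$ on $B_{\Lambda}$. By the theorem on formal functions, they lie in $Q$. Finally, (\ref{e-local}) shows that $s$ is $\lambda$-close to $s_v$, with $\delta(\tau) := \gamma_v(\tau\xi_v)$.
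\end{proof}

\section{Connecting rational sections}\label{s-conn}

In this section, we prove the statement (I) of the introduction (Theorem \ref{t-conn}). We keep Notation \ref{n-test}.

\subsection{Integral points}

Let $T$ be either $\Spec k$ or $\A^1_k$. Let $Y \subset \A^m$ be a closed subscheme that is smooth over $O \otimes_k k[T]$.

\begin{dfn}\label{d-Pi}
For a $k[T]$-algebra $R$, let $O_R$ be the localisation of $O \otimes_k R$ at the elements that are units modulo $t$. An {\em integral point} of $Y$ over $R$ is an element of $Y(O_R)$.

Write $O$ as an increasing union of finite-dimensional $k$-subspaces $V_e \ni 1$. Let $S_e \subset T \times V_e^{m+1}$ be the subscheme of the triples $(h, q, p)$ such that $q$ has no zero on $D$ and $p/q$ satisfies the equations of $Y$. For a point $h$ of the scheme $T$, we set
\[
\Pi(Y_h) := \varinjlim_e \pi_0(S_{e, h}),
\]
where $S_{e, h}$ is the fibre over $\kappa(h)$. We write $\Pi(Y)$ when $T = \Spec k$.
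\end{dfn}

An integral point $p/q$ over a field containing $\kappa(h)$ has a class in $\Pi(Y_h)$. This class does not depend on the fraction chosen. Indeed, $(q, p)$ is connected to $(qq', pq')$, because the elements $q' \in V_e$ without zeros on $D$ form an irreducible variety containing $1$. For an integral point over a $\kappa(h)$-algebra $R$, the class is locally constant on $\Spec R$.

\subsection{Local data}

Let $\Lambda$ be a test ring over $T$. We say that $s_v \in Y(Q_v)$ is {\em integral at} $\p \in \Spec\Lambda$ if its coordinates lie in $\Lambda[[t]]_{(\p, t)}$. This is an open condition on $\p$. If $s \in Y(Q)$ is integral at $\p$ for every $v \in D$, then $s$ is an integral point over a neighbourhood of $\p$, because $\MO_{B_{\Lambda}, (v, \p)} \to \Lambda[[t]]_{(\p, t)}$ is faithfully flat.

\begin{dfn}\label{d-datum}
A {\em local datum} consists of the following.
\begin{enumerate}
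\item A test ring $\Lambda$ over $T$ which is a domain, and $0 \neq \lambda \in \m$, such that $\Spec\Lambda[1/\lambda]$ maps to a single point $h \in T$.
\item Points $s_0 \in Y(Q/\lambda)$ and $s_v \in Y(Q_v)$ that satisfy the assumptions of Proposition \ref{p-approx}.
\end{enumerate}
We require that the open set $V \subset \Spec\Lambda[1/\lambda]$ where all the $s_v$ are integral be non-empty. A {\em solution} is a lift $s \in Y(Q)$ of $s_0$ that is $\lambda$-close to all the $s_v$.
\end{dfn}

Note that $s_0$ need not be integral. Solutions exist by Proposition \ref{p-approx}. Since $s - s_v \in R_v^m$, a solution is integral on the irreducible scheme $V$, and hence has a class in $\Pi(Y_h)$.

\begin{lem}\label{l-unique}
All the solutions of a local datum have the same class.
\end{lem}

\begin{proof}
Let $s = s_v + \delta_v(\lambda)$ and $s' = s_v + \delta'_v(\lambda)$ be solutions. Write $s' = s + \lambda\omega$ with $\omega \in Q^m$. Set
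\[
\Lambda' := \Lambda[[\tau, \tau']]/(\tau\tau'), \qquad \lambda' := \tau + \tau' - \lambda.
\]
The ring $\Lambda'$ embeds in $\Lambda[[\tau]] \times \Lambda[[\tau']]$. The ring $\Lambda'/\lambda'$ embeds in $\Lambda \times \Lambda$ through the substitutions $(\tau, \tau') = (\lambda, 0)$ and $(0, \lambda)$. By flatness, the same holds for the associated rings $Q$ and $Q_v$. Checking on each factor, we see that
\[
s + \tau'\omega \in Y(Q(\Lambda')/\lambda'), \qquad s_v + \delta_v(\tau) + \delta'_v(\tau') \in Y(Q_v(\Lambda')),
\]
and that the second point lifts the first. The condition $(*)$ holds by base change. Hence Proposition \ref{p-approx} gives $\widetilde s \in Y(Q(\Lambda'))$ that is integral on the inverse image $V'$ of $V$, and that specialises to $s$ and $s'$ under the two substitutions. The scheme $V'$ is connected, as it is the union of two irreducible schemes meeting along $V$.
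\end{proof}

We call this the {\em class} of the datum. Let $\phi : \Lambda \to \Lambda_1$ be a homomorphism over $T$ to a test domain, not necessarily local, such that $\ker\phi \in V$ and $\phi(\lambda)$ is not a unit. An element of $L \otimes_k \Lambda$ or $\Lambda[[t]]$ is non-zero modulo $\m$ exactly when one of its coefficients is a unit. Hence $\phi$ induces $Q(\Lambda) \to Q(\Lambda_1)$ and $Q_v(\Lambda) \to Q_v(\Lambda_1)$. Suppose that the pullback of the datum satisfies $(*)$. Then the pullback of a solution is a solution, so that the two data have the same class.

\begin{lem}\label{l-surface}
Let $\Sigma$ be a smooth surface over $k$ with a morphism to $T$. Let $\lambda$ be a non-zero function on $\Sigma$ whose zero set $\Gamma$ is connected, and let $\Sigma^{\circ} \subset \Sigma \setminus \Gamma$ be a dense open subset. Call $\Spec\Lambda \to \Sigma$ a {\em test map} if $\Lambda$ is a test domain whose closed point maps to $\Gamma$ and whose generic point maps to $\Sigma^{\circ}$.

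Suppose that a local datum with the element $\lambda$ is attached to each test map, compatibly with pullback by $\Sigma$-morphisms, and that $V$ always contains the inverse image of $\Sigma^{\circ}$. Then all the test maps centred at closed points of $\Gamma$ give the same class.
\end{lem}

\begin{proof}
A test map centred at a closed point $x$ factors through $\widehat\MO_{\Sigma, x}$, so that its class depends only on $x$. It suffices to compare two closed points $x$ and $x'$ on an irreducible component of $\Gamma$, with generic point $\zeta$. Write $\widehat\MO_{\Sigma, \zeta} = \kappa(\zeta)[[\pi]]$. Localise $\widehat\MO_{\Sigma, x}$ at a prime over $\zeta$ and complete. By excellence, we get a discrete valuation ring with uniformiser $\pi$ whose residue field $\kappa_x$ is separable over $\kappa(\zeta)$. By Cohen's theorem, this ring is $\kappa_x[[\pi]]$, compatibly with $\kappa(\zeta)[[\pi]]$. Embed $\kappa_x$ and $\kappa_{x'}$ over $\kappa(\zeta)$ in an algebraically closed field $\Omega$. The resulting test map $\Spec\Omega[[\pi]] \to \Sigma$ factors through both $\widehat\MO_{\Sigma, x}$ and $\widehat\MO_{\Sigma, x'}$.
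\end{proof}

\subsection{A pencil of covers}

\begin{thm}\label{t-conn}
Let $X \subset \P^m_L$ be a smooth projective variety. Let $\MX_O \subset \A^m_O$ be a closed subscheme, smooth over $O$, with generic fibre $X \cap \A^m$. Let $X^{\circ} \subset X \cap \A^m$ be a dense open subset such that $X^{\circ}_{L'}$ is the domain of a chart, where $L'/L$ is finite Galois and unramified outside $D$. Fix $z_v \in \MX_O(\widehat O_v) \cap X^{\circ}(L_v)$ for $v \in D$. Then the following hold.
\begin{enumerate}
\item For every $\nu$, there is $\sigma \in \MX_O(O)$ such that $\sigma \equiv z_v \bmod t^{\nu}$ for all $v \in D$.
\item If $\nu \gg 0$, then any two such points $\sigma$ and $\sigma'$ have the same class in $\Pi(\MX_O)$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), it suffices to prove $\MX_O(O) \neq \emptyset$, since we may replace $\MX_O$ by a thin model.

Let $f_1 \in O[w]$ be the minimal polynomial of an integral primitive element of $L'/L$, and let $d$ be its degree. Fix distinct $\mu_1, \dots, \mu_d \in k$. Set $T := \Spec k[h]$ and
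\[
f := hf_1 + (1-h)\prod_{i=1}^d (w - \mu_i).
\]
Let $Y \subset \A^{md}$ be the Weil restriction, from $O[h, w]/(f)$ to $O[h]$, of the base change of $\MX_O$. It is smooth over $O[h]$ \cite[7.6]{BLR90}. An integral point of $Y$ over $R$ is an element of $\MX_O(O_R[w]/(f))$. In particular, $\sigma$ and $\sigma'$ define integral points of $Y$ over $k[h]$. Let $\eta$ be the generic point of $T$.

\setcounter{step}{0}
\begin{step}\label{s1-conn}
$\Pi(Y_{\eta}) \neq \emptyset$. If $\nu \gg 0$, then $\sigma$ and $\sigma'$ have the same class in $\Pi(Y_{\eta})$.
\end{step}

\begin{proof}[Proof of Step \ref{s1-conn}]
Set $O' := O[w]/(f_1)$ and $O'_v := O' \otimes_O \widehat O_v$. The latter is an open subring of $L' \otimes_L L_v$. Write $\rho = (p_1/q, \dots, p_m/q)$ with polynomials over $L'$ such that $\{q \neq 0\} \subset W$ and every $q(a(z_v))$ is invertible in $L' \otimes_L L_v$. Let $u$ be a variable. Suppose that $\alpha \in L'[u]^M$ satisfies $\alpha - a(z_v) \in t^jO'_v[u]^M$ for all $v \in D$, where $j$ is sufficiently large. Then
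\[
q(\alpha)/q(\alpha|_{u=0}) \in 1 + tO'[u], \qquad p_i(\alpha)/q(\alpha|_{u=0}) \in O'[u],
\]
as can be checked in each $O'_v[u]$. Therefore, $\rho(\alpha)$ is an integral point of $Y$ over $k[u]$ with $h=1$, and its specialisation at every value of $u$ is a point of $X^{\circ}$.

We shall build local data from $\rho(\alpha)$, with $\lambda := h-1$. They satisfy $(*)$. Indeed, $L'$ embeds in $Q_c$ over $L$ for $c \notin D$, because $R_c$ is strictly henselian and $L'/L$ is unramified there. Thus $X^{\circ}_{Q_c}$ is the domain of a chart, and Weil restriction preserves open immersions and affine spaces.

First, take a constant $\alpha$ as above, which exists by weak approximation on $\A^M_{L'}$. Set $\Lambda := k[[\lambda]]$ and $s_0 := \rho(\alpha)$. Since $Y$ is smooth, $s_0$ has lifts $s_v \in Y(R_v)$. The class of this datum is an element of $\Pi(Y_{\eta})$.

Next, take $\alpha := (1-u)a(\sigma) + ua(\sigma')$, which is allowed for $\nu \gg 0$. The ring $k[u][[\lambda, t]]$ is complete along the ideal $(\lambda u(u-1))$. Since $Y$ is smooth and affine, there is $s_v \in Y(k[u][[\lambda, t]])$ that restricts to $\rho(\alpha)$ for $\lambda=0$, to $\sigma$ for $u=0$, and to $\sigma'$ for $u=1$. Pulling back $\rho(\alpha)$ and the $s_v$, we attach a local datum to each test map to $\Sigma := \Spec k[u, \lambda]$, with $\Sigma^{\circ} := \{\lambda \neq 0\}$. For the test maps $\Spec k[[\lambda]] \to \Sigma$ given by $u=0$ and $u=1$, the points $\sigma$ and $\sigma'$ are solutions. We conclude by Lemma \ref{l-surface}.
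\end{proof}

\begin{step}\label{s2-conn}
The assertion (1) holds.
\end{step}

\begin{proof}[Proof of Step \ref{s2-conn}]
We describe how to specialise to $h=0$. Let $\overline Y$ be the Weil restriction of $X$ along $L[h, w]/(f)$, taken over the open subset of $\A^1_L$ where $f$ is separable. It is projective over this open subset, which contains $h=0$.

Let $\Lambda$ be a test domain over $T$ with $0 \neq h \in \m$, and set $\lambda := h$. Let $\widetilde s \in \overline Y(Q) = X(Q[w]/(f))$. By Hensel's lemma, $f$ has a unique root $w_v \in \widehat O_v[[h]]$ with $w_v \equiv \mu_1 \bmod h$. Set
\begin{equation}\label{e-sheet}
s_0 := (\widetilde s \bmod \lambda)|_{w=\mu_1} \in X(Q/\lambda), \qquad s_v := \widetilde s|_{w=w_v} \in X(Q_v).
\end{equation}
Suppose that the reduction $\overline s$ of $s_0$ lies in $\A^m$, and that $\widetilde s$ is an integral point of $Y$ over a dense open subset of $\Spec\Lambda[1/\lambda]$. Then each $s_v$ is integral on this open subset. For $c \notin D$, the variety $X$ is retract rational over $\Omega((t_c))$, since this field contains $L'$. By Theorem \ref{t-Ban}, it has a chart containing $\overline s$. A coefficient field of $\Lambda$ gives an $L$-homomorphism $\Omega((t_c)) \to Q_c$, and hence $(*)$ holds. Therefore, (\ref{e-sheet}) is a local datum for the constant scheme $\MX_O$, and it has a class in $\Pi(\MX_O)$.

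The condition $\overline s \in \A^m$ can be arranged by replacing the homogeneous coordinate $x_0$ with
\begin{equation}\label{e-x0}
x_0 + \epsilon_1x_1 + \cdots + \epsilon_mx_m \qquad (\epsilon_i \in tO).
\end{equation}
This replaces $\MX_O$ by another open subscheme of its closure in $\P^m_O$, with the same fibres over $D$. Hence it changes neither the integral points over any ring nor the set $\Pi(\MX_O)$.

By Step \ref{s1-conn}, some $S_{e, \eta}$ has a closed point. Its residue field is the function field of a smooth curve $T'$ that is finite over $T$. Take $0' \in T'$ over $h=0$, and set $\Lambda := \widehat\MO_{T', 0'}$. Since $Q$ is a discrete valuation ring, our point extends to $\widetilde s \in \overline Y(Q)$. After a change (\ref{e-x0}), we obtain a local datum. Thus $\Pi(\MX_O) \neq \emptyset$. As $k$ is algebraically closed, $\MX_O(O) \neq \emptyset$.
\end{proof}

\begin{step}\label{s3-conn}
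The assertion (2) holds.
\end{step}

\begin{proof}[Proof of Step \ref{s3-conn}]
By Step \ref{s1-conn}, $\sigma$ and $\sigma'$ lie in one connected component of some $S_{e, \eta}$. This component is geometrically connected, as it has a rational point. Hence there are a finite extension $k(T')$ of $k(T)$ and a chain of morphisms $G_j \to S_{e, \eta}$ leading from $\sigma$ to $\sigma'$, where each $G_j$ is a smooth geometrically connected curve over $k(T')$ with two rational end points. Take the smooth curve $T'$ so that exactly one point $0' \in T'$ lies over $h=0$.

Extend $G_j$ to a smooth surface $\Sigma_j$ that is projective over $T'$. Its fibre $\Gamma_j$ over $0'$ is connected. The morphism $G_j \to S_e$ extends to an open subset $\Sigma^{\circ}_j \subset \Sigma_j \setminus \Gamma_j$, and it induces a rational map $(\Sigma_j)_L \dashrightarrow \overline Y$.

Write the homogeneous coordinates of this map as $\sum_i l_i \otimes \psi_{i, r}$, where the $l_i \in L$ are linearly independent over $k$ and $\psi_{i, r} \in k(\Sigma_j)$. After blowing up closed points of $\Sigma_j$, we may assume that the $\psi_{i, r}$ define a morphism from $\Sigma_j$ to a projective space. Then the map to $\overline Y$ is defined at $x_L$ for every closed point $x \in \Gamma_j$. Hence every test map to $\Sigma_j$ gives a point $\widetilde s \in \overline Y(Q)$, compatibly with pullback.

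Let $\overline s_x \in X(L)$ be the reduction attached to $x \in \Gamma_j(k)$ by (\ref{e-sheet}). The vectors $(\epsilon_i) \in (tV_e)^m$ for which (\ref{e-x0}) vanishes at $\overline s_x$ form an affine subspace that is empty or of codimension $\geq \dim V_e$. We may assume $\dim V_e \geq 2$. Since the $\Gamma_j$ are finitely many curves, a general change (\ref{e-x0}) achieves $\overline s_x \in \A^m$ for all $j$ and all $x \in \Gamma_j(k)$. The same then holds at the generic points of $\Gamma_j$.

Thus (\ref{e-sheet}) attaches a local datum for $\MX_O$ to each test map to $\Sigma_j$. An end point of $G_j$ extends to a test map $\Spec\widehat\MO_{T', 0'} \to \Sigma_j$, whose datum depends only on the corresponding point of $S_e(k(T'))$. By Lemma \ref{l-surface}, all the end points give the same class in $\Pi(\MX_O)$. At the two ends of the chain, $\sigma$ and $\sigma'$ are themselves solutions.
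\end{proof}
The theorem follows from Step \ref{s2-conn} and Step \ref{s3-conn}.
\end{proof}

\section{Components of the space of sections}\label{s-comp}

In this section, we turn the connectedness obtained above into a relation between irreducible components (Proposition \ref{p-orbit}). We begin with rational curves in a single fibre.

\subsection{Rational curves on retract rational varieties}

\begin{lem}\label{l-curves}
Let $X$ be a smooth projective variety over an algebraically closed field, with a non-empty chart $(X^{\circ}, W, a, \rho)$. Then the following hold.
\begin{enumerate}
\item Let $R$ and $R'$ be numerically equivalent good curves with $R(0) = R'(0) = x \in X^{\circ}$. Then we can deform them, fixing the image of $0$, and attach the same number of standard curves to each, so that the two trees are limits of one irreducible family of free curves sending $0$ to $x$.
\item $\Pic X$ is torsion-free, and the classes of rational curves generate $\Hom(\Pic X, \Z)$.
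\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be as in Definition \ref{d-standard}. Choose an open subset $X^{\flat} \supset X^{\circ}$, with complement of codimension $\geq 2$, on which $a$ extends to a morphism to $\P^M$ and $a^{-1}(Z)$ is set-theoretically a disjoint union of smooth prime divisors $E_j$. Let $H$ be very ample. The composite of $\rho$ with the embedding by $H$ is given by forms $\rho_i$ of some degree $d$, whose common zero set is $Z$. The sections $\rho_i \circ a$ cut out a divisor $\sum \nu_jE_j$, and we have
\begin{equation}\label{e-H}
H = d \cdot a^*\MO(1) - \sum \nu_jE_j \qquad \text{in } \Pic X^{\flat} = \Pic X.
\end{equation}
Fix a positive integer $\nu \geq \max \nu_j$. A {\em marked map} is a morphism $\alpha : \P^1 \to \P^M$ together with distinct points $p_{j, i}$ ($1 \leq i \leq n_j$) and $\nu$-jets $\iota_{j, i}$ at these points, with values in $X^{\flat}$, such that
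\begin{itemize}
\item $\iota_{j, i}$ meets $E_j$ transversally and the $\nu$-jet of $\alpha$ at $p_{j, i}$ is $a \circ \iota_{j, i}$;
\item $\alpha$ meets $Z$ at no other point.
\end{itemize}
The common divisor of the $\rho_i \circ \alpha$ is then $\sum \nu_jp_{j, i}$. Hence $\rho \circ \alpha$ varies algebraically with the marked map, and
\begin{equation}\label{e-deg}
H \cdot (\rho \circ \alpha) = d\deg\alpha - \sum n_j\nu_j.
\end{equation}

We prove (1). After a general deformation fixing the image of $0$, the good curve $R$ lies in $X^{\flat}$ and meets the $E_j$ transversally. Then $\alpha := a \circ R$ is a marked map, whose degree $n$ and numbers $n_j$ depend only on the numerical class of $R$. For $e \gg 0$, consider the marked maps of degree $n+e$, with these $n_j$, that send $0$ to $a(x)$. The points and jets form a smooth irreducible variety, and they impose independent linear conditions on the forms defining the map. Hence these marked maps form an open subset $\mathcal P$ of a projective bundle over an irreducible variety.

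Let $P$ be a binary form with general simple zeros $r_1, \dots, r_e$. Let $\Theta$ be a form of degree $n+e$ that vanishes at $0$, vanishes to order $\nu+1$ at the $p_{j, i}$, and is non-zero at the $r_i$. For a general constant vector $\gamma$, set
\[
\alpha_{\epsilon} := P\alpha + \epsilon\Theta\gamma.
\]
Near $\epsilon=0$, this is a morphism on the blowup of $\P^1 \times \A^1$ at the points $(r_i, 0)$. The exceptional curves map to the lines joining $\alpha(r_i)$ and $\gamma$, which avoid $Z$. The jets at the $p_{j, i}$ do not depend on $\epsilon$. Therefore, $\alpha_{\epsilon} \in \mathcal P$ for general $\epsilon$, and $\rho \circ \alpha_{\epsilon}$ specialises to $R$ with $e$ standard curves attached. Since all components of this tree are free, so is the general $\rho \circ \alpha_{\epsilon}$. The same argument applies to $R'$ with the same $\mathcal P$, which proves (1).

We prove (2). For each $j$, there is a marked map with exactly one marked point, lying over $E_j$. Indeed, a general map of large degree with a given jet avoids $Z$ elsewhere, as $Z$ has codimension $\geq 2$. Let $\ell$ be any prime number. Suppose that $H - H'$ has degree divisible by $\ell$ on every rational curve, where $H$ and $H'$ are very ample. Let $d'$ and $\nu'_j$ be the numbers attached to $H'$, and take $\nu$ large enough for both. Standard curves give $d \equiv d' \bmod \ell$. Then (\ref{e-deg}) gives $\nu_j \equiv \nu'_j \bmod \ell$. By (\ref{e-H}), we get $H - H' \in \ell\Pic X$. Since $\Pic X$ is finitely generated and $\ell$ is arbitrary, (2) follows.
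\end{proof}

\subsection{Nodal sections}

\begin{nota}\label{n-model}
Let $B$ be a smooth projective curve over a finite field $\F$. Set $K := \F(B)$, $k := \overline\F \subset \overline K$, and $G := \Gal(K^s/K)$. Let $X$ be a smooth projective variety over $K$ such that $X_{K^s}$ is retract rational. Set $N := \Hom(\Pic X_{\overline K}, \Z)$.
\begin{enumerate}
\item By Theorem \ref{t-Ban}, finitely many charts cover $X_{\overline K}$. Take a dense open subset $U \subsetneq B$ over which $X$ has a smooth projective model $\MX_U$. Shrinking $U$, we spread out the charts over an integral curve $U'$ finite over $U_k$, so that they cover every fibre and their indeterminacy loci have codimension $\geq 2$ in every fibre.
\item The standard curves of one chart are parametrised by a variety that is smooth, with geometrically irreducible fibres, over an open subset of $\MX_U \times_U U'$. We list these families and their finitely many conjugates under $\Gal(k/\F)$ as $\theta_1, \dots, \theta_s$. Their members are called {\em standard teeth}.
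\item Let $\MX \to B$ be a smooth quasi-projective model extending $\MX_U$, which is a thin model $\MX_O$ near $D := B \setminus U$. Set $\mathcal T := T_{\MX/B}$.
\end{enumerate}
\end{nota}

We work over $k$ and its algebraically closed extensions. A section $\sigma$ of $\MX \to B$ is {\em free} if $H^1(B, \sigma^*\mathcal T(-b))=0$ for some point $b$. Free sections form a smooth scheme. Let $I$ be the set of its connected components over $k$. The members of each component pass through the general point of the general fibre.

A {\em nodal section} is a $B$-morphism $g : C \to \MX$, where the nodal curve $C$ consists of $B$ with trees of rational curves attached at points of $U$. We call $g|_B$ its {\em handle}. The stack $\mathfrak M$ of such curves $C$ is smooth. We say that $g$ is {\em unobstructed} if the obstruction map
\[
\ob : T_C\mathfrak M \to H^1(C, g^*\mathcal T)
\]
is surjective. In this case, the stack of nodal sections is smooth at $g$. We say that $g$ is {\em flexible} if it is unobstructed and deforms to a free section. Then $g$ determines an element $[g] \in I$, which is locally constant in families.

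\begin{lem}[cf.\ {\cite[Section 2]{GHS03}}]\label{l-teeth}
The following hold.
\begin{enumerate}
\item A flexible nodal section stays flexible if free curves in fibres over $U$ are attached at smooth points.
\item Every nodal section becomes flexible after attaching suitable standard teeth.
\item A pointed tree of rational curves in a fibre over $U$ deforms, after attaching suitable standard teeth, to a good curve through the same point.
\end{enumerate}
\end{lem}

\begin{proof}
Attaching a free curve does not change $H^1(C, g^*\mathcal T)$, and it can only enlarge the image of $\ob$. When $g$ deforms to a free section, the attached free curves deform with it. For the resulting comb, $H^1$ of $\mathcal T(-b)$ vanishes for a general point $b$. Hence the comb smooths to a free section, which proves (1).

Suppose that a free curve $R$ is attached at a point with local coordinate $x$. Up to sign, $\ob$ sends the smoothing $xy = \epsilon$ of the new node to the coboundary of the polar part $R'(0)/x$. By Serre duality, the classes obtained from standard teeth at general points of the components of $C$ span $H^1(C, g^*\mathcal T)$. Attach two disjoint sets of teeth, each of which spans. Then $\ob$ stays surjective on the hyperplane that preserves any one node. Hence a general deformation is a section $\sigma$ with $H^1(B, \sigma^*\mathcal T)=0$. With one more standard tooth, $H^1$ of $\mathcal T(-p)$ vanishes for a point $p$ on this tooth, so that a general deformation is free. This proves (2).

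For (3), the same argument, with $\mathcal T$ twisted down at the marked point, deforms the tree to a free curve. After attaching two more standard teeth, it smooths to a good curve.
\end{proof}

For $Z \in I$, the sections in $Z$ with one tooth of type $\theta_i$ attached form a non-empty irreducible family. It determines an element $Z + \theta_i \in I$. A standard tooth follows any one-parameter deformation of its point of attachment, locally and after a finite base change. Hence attaching such a tooth to a flexible $g$, at any smooth point, gives the class $[g] + \theta_i$. In particular, the operators $\theta_i$ commute. Let $I'$ be the set obtained from $I$ by inverting them.

For an arbitrary nodal section $g$, attach $n_i$ teeth of each type $\theta_i$ to get a flexible $g^+$, and set
\[
\cl(g) := [g^+] - \sum n_i\theta_i \in I'.
\]
This is well defined: given two choices of teeth, we move them apart and attach both. Since teeth follow deformations, $\cl$ is constant in families over connected smooth curves.

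\subsection{The action of the lattice}

Let $N^+ \subset N$ be the set of classes of good curves on $X_{\overline K}$. It is $G$-stable. A good curve with a free curve attached smooths to a good curve. Hence $N^+$ is closed under addition, and the classes of standard curves are differences of elements of $N^+$. By Lemma \ref{l-curves}(2) and Lemma \ref{l-teeth}(3), $N^+$ generates $N$.

\begin{lem}\label{l-action}
The semigroup $N^+$ acts on $I'$, commuting with the $\theta_i$, so that the following hold.
\begin{enumerate}
\item Let $\Omega \supset \overline K$ be algebraically closed, and let $b \in B(\Omega)$ be the induced point. If a good curve of class $\beta$ is attached at $b$ to a free section $\sigma$ over $\Omega$, then the result has class $[\sigma] + \beta$.
\item $\gamma(\zeta + \beta) = \gamma\zeta + \gamma\beta$ for $\gamma \in G$, where $G$ acts on $I'$ through $\Gal(k/\F)$.
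\end{enumerate}
\end{lem}

\begin{proof}
Let $Z \in I$. Take for $\sigma$ a geometric generic point of the irreducible scheme $Z \times_k \overline K$. Then $\sigma(b)$ lies over the generic point of $X_{\overline K}$, so that a good curve $R$ of class $\beta$ passes through it. Define $Z + \beta \in I'$ as the class of $\sigma \cup R$. By Lemma \ref{l-curves}(1) and Lemma \ref{l-teeth}(1), this does not depend on $R$. We obtain (1) by deforming $\sigma$, and (2) by transport of structure.

Let $g$ be a free section with free curves attached, and let $p$ be a smooth point of $g$ over $b$. Since $H^1(C, g^*\mathcal T)=0$, we can smooth $g$ while keeping $p$ over $b$. Hence attaching a good curve of class $\beta$ at $p$ gives the class $[g] + \beta$. This shows that $\beta$ commutes with the $\theta_i$, and hence acts on $I'$. It also shows that a chain $\sigma \cup R \cup R'$ of good curves with classes $\beta$ and $\beta'$ has class $(Z + \beta) + \beta'$. Smoothing $R \cup R'$ first, we see that this class is equal to $Z + (\beta + \beta')$.
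\end{proof}

Let $I''$ be obtained from $I'$ by inverting $N^+$. The group $N$ acts on $I''$. We also write $\cl(g)$ for the image of this class in $I''$.

\begin{prop}\label{p-orbit}
The following hold.
\begin{enumerate}
\item If two sections $\sigma$ and $\sigma'$ over $k$ have the same class in $\Pi(\MX_O \times_{\F} k)$, then $\cl(\sigma') \in \cl(\sigma) + N$.
\item If Frobenius has a fixed point on $I''$, then it has a fixed point on $I$.
\end{enumerate}
\end{prop}

\begin{proof}
A good curve attached to a free section can be moved to the generic fibre. Hence attaching it preserves the $N$-orbit of the class. The same is true of a standard tooth, since we can first attach a good curve meeting it and then smooth their union. By Lemma \ref{l-teeth}(2) and (3), applied to the handle and to the trees respectively, every nodal section has its class in the same $N$-orbit as its handle.

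For (1), we may assume that $\sigma$ and $\sigma'$ belong to an integral point over a connected smooth curve $S$. This is a rational map $B \times S \dashrightarrow \MX$ that is defined along $D \times S$ and at the generic point of each $B \times \{s\}$. Since $\MX_U$ is projective over $U$, stable reduction turns it, after a finite base change, into a family of nodal sections whose handles are the given sections. As $\cl$ is constant in this family, (1) follows.

For (2), note that every element of $N^+$ is a summand of a $G$-invariant element of $N^+$. After adding a large $G$-invariant element, a fixed point of $I''$ comes from $\zeta \in I'$. Then $\zeta$ and its Frobenius conjugate have the same image in $I''$. After adding another $G$-invariant element, they become equal in $I'$. The same argument with the invariant operator $\sum \theta_i$ gives a fixed point on $I$.
\end{proof}

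\section{Proofs of the main theorems}\label{s-main}

In this section, $K$ and $X$ are as in Notation \ref{n-model}, and $K'$ and $X^{\circ}$ are as in Lemma \ref{l-basic}. We fix an embedding $X \subset \P^m_K$ and assume that $X^{\circ} \subset \A^m$. Since $H^3(K, \mathbb G_m)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{e-HS}
\Br K \to \Br_1 X \to H^1(K, \Pic X_{K^s}) \to 0.
\end{equation}
By Lemma \ref{l-curves}(2), the last group is the finite group $H^1(\Gal(K'/K), \Pic X_{K^s})$.

\subsection{Rational points}

\begin{thm}\label{t-points}
Let $(z_v) \in \prod_v X(K_v)$ be orthogonal to $\Br_1 X$. Fix a finite set $D$ of places and $\epsilon > 0$. Then, for all $r \gg 0$, there is a point of $X(K_r)$ whose distance from $z_v$ is less than $\epsilon$ at every place of $K_r$ over each $v \in D$.
\end{thm}

\begin{proof}
Choose $A_1, \dots, A_n \in \Br_1 X$ representing all the elements of $H^1(K, \Pic X_{K^s})$. Enlarge $D$ so that $U := B \setminus D$ is as in Notation \ref{n-model}, the extension $K'/K$ is unramified over $U$, and $A_j \in \Br\MX_U$ for all $j$. Then $A_j(z_v)=0$ for $v \notin D$. Evaluation of Brauer classes is locally constant, so that we may move $z_v$ into $X^{\circ}$ for $v \in D$. We have $\sum_{v \in D} \inv_v A_j(z_v)=0$. By class field theory, we may subtract a class of $\Br U$ from each $A_j$ and assume that $A_j(z_v)=0$ for all $v$.

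Let $\MX$ be obtained by gluing $\MX_U$ with a thin model of sufficiently large order. It is quasi-projective, being open in the closure of $X$ in a projective bundle over $B$. Its sections have the required distance from the $z_v$.

\setcounter{step}{0}
\begin{step}\label{s1-points}
Each $A_j$ is the class of an Azumaya algebra $\mathcal A_j$ on $\MX$.
\end{step}

\begin{proof}[Proof of Step \ref{s1-points}]
Let $v \in D$. Since $A_j(z_v)=0$, the class $A_j$ vanishes on the henselisation of $X_{K_v}$ at $z_v$, and hence on an \'etale neighbourhood of $z_v$ with a rational point over it. By Subsection \ref{ss-nota}(\ref{n-ift}), it vanishes at all points sufficiently close to $z_v$, over all complete extensions. As the order of the thin model is large, $A_j$ vanishes over the completion of $K(X)$ along the fibre $\MX_v$. Thus $A_j$ extends over the generic point of $\MX_v$. By purity \cite{Ces19}, it belongs to $\Br\MX$. By Gabber's theorem \cite[Theorem 4.2.1]{CTSk21}, it comes from an Azumaya algebra.
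\end{proof}

By Theorem \ref{t-conn}(1), there is a section $\sigma$ over $k$ that is as close as we wish to the $z_v$ at all points of $D_k$. Let $\varphi \in G$ lift Frobenius. Since $z_v$ is defined over $K_v$, the conjugate $\varphi\sigma$ is equally close. By Theorem \ref{t-conn}(2) and Proposition \ref{p-orbit}(1), there is $\beta \in N$ such that
\begin{equation}\label{e-beta}
\varphi\cl(\sigma) = \cl(\varphi\sigma) = \cl(\sigma) + \beta.
\end{equation}

\begin{step}\label{s2-points}
The image of $\beta$ in the coinvariants $N_G$ is zero.
\end{step}

\begin{proof}[Proof of Step \ref{s2-points}]
For a morphism $g : C \to \MX$ from a proper nodal curve over an algebraically closed field, we have $g^*\mathcal A_j \simeq \End(\mathcal E)$ for a vector bundle $\mathcal E$. Set
\[
\deg_j(g) := \deg\mathcal E/\operatorname{rank}\mathcal E \in \Q/\Z.
\]
This is additive in the components of $C$. It is locally constant in families, because $\mathcal E$ deforms by $H^2(C, \MO_C)=0$. It is invariant under Frobenius, as $\mathcal A_j$ is defined over $\F$.

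Since $A_j \in \Br_1 X$, we have $\mathcal A_j|_{X_{K^s}} \simeq \End(\mathcal E_j)$. Set
\[
\chi_j := \det\mathcal E_j \otimes \frac{1}{\operatorname{rank}\mathcal E_j} \in (\Pic X_{K^s} \otimes \Q/\Z)^G = \Hom(N_G, \Q/\Z).
\]
Attaching a good curve of class $\beta'$ increases $\deg_j$ by $\chi_j(\beta')$, and attaching a tooth of type $\theta_i$ increases it by a constant. Hence $\deg_j$ extends to $I''$, compatibly with $\cl$. By (\ref{e-beta}) and $\deg_j(\varphi\sigma) = \deg_j(\sigma)$, we get $\chi_j(\beta)=0$. The same argument with degrees of line bundles on $\MX$ shows that $\beta$ is orthogonal to $\Pic X$, which has finite index in $(\Pic X_{K^s})^G$.

Consider the exact sequence
\[
(\Pic X_{K^s})^G \otimes \Q \to (\Pic X_{K^s} \otimes \Q/\Z)^G \to H^1(K, \Pic X_{K^s}) \to 0.
\]
For $\gamma \in G$, write $\gamma\mathcal E_j \simeq \mathcal E_j \otimes H_{\gamma}$ with a line bundle $H_{\gamma}$. The cocycle $(H_{\gamma})$ represents the image of $\chi_j$. Up to sign, it also represents the image of $A_j$ in (\ref{e-HS}). Therefore, every character of $N_G$ vanishes on $\beta$.
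\end{proof}

By Lemma \ref{l-action}(2), the element $\gamma\beta' - \beta'$ acts trivially on $I''$ for all $\beta' \in N$ and $\gamma \in \Gal(K^s/Kk)$. By Step \ref{s2-points}, we may thus assume that $\beta = \beta' - \varphi\beta'$ for some $\beta' \in N$. Then $\cl(\sigma) + \beta'$ is fixed by Frobenius. By Proposition \ref{p-orbit}(2), the scheme of free sections has a geometrically irreducible component defined over $\F$. By the Lang--Weil estimate, this component has a point over the extension of $\F$ of degree $r$ for all $r \gg 0$.
\end{proof}

\subsection{Zero-cycles}

We use the following two results on a smooth projective separably rationally connected variety over a local field.
\begin{enumerate}
\item[(A)] If it has smooth projective separably rationally connected reduction, then $A_0=0$ (\cite{KSz03}, cf.\ \cite[Theorem 2]{Kol04}).
\item[(B)] Through every rational point, there is a very free curve defined over the local field \cite[Theorem 1.4]{Kol99}.
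\end{enumerate}

\begin{thm}\label{t-cycles}
Let $(z_v) \in \prod_v \CH_0(X_{K_v})$ be orthogonal to $\Br_1 X$. Then there is $z \in \CH_0(X)$ whose image in $\CH_0(X_{K_v})$ is $z_v$ for every $v$.
\end{thm}

\begin{proof}
Since $(z_v)$ is orthogonal to $\Br K$, all the $z_v$ have the same degree $d$. Take a non-empty finite set $D$ such that $X(K_v) \neq \emptyset$ and $A_0(X_{K_v})=0$ for $v \notin D$. This is possible by (A), the Lang--Weil estimate, and Hensel's lemma.

\setcounter{step}{0}
\begin{step}\label{s1-cycles}
We may assume that $d>0$ and that, for each $v \in D$, the class $z_v$ is represented by a closed subscheme $\Spec E_v$ that is \'etale over $K_v$.
\end{step}

\begin{proof}[Proof of Step \ref{s1-cycles}]
We are free to add the same multiple of a closed point $P \in X$ to all the $z_v$. Fix $v \in D$ and a cycle representing $z_v$. Blow up $X_{K_v}$ at the points in the supports of $z_v$ and $P$. Take a very ample line bundle that restricts to $\MO(1)$ on each exceptional projective space, and let $C$ be the normalisation of a general complete intersection curve. By Bertini's theorem, $C$ is geometrically integral. Over each point blown up, it has a point with the same residue field. Hence $z_v$ and $P$ lift to divisors on $C$. For $n \gg 0$, the divisor $z_v + nP$ is very ample on $C$, and a general member of its linear system is \'etale over $K_v$ and embeds in $X_{K_v}$.
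\end{proof}

\begin{step}\label{s2-cycles}
There are an extension $E/K$ of degree $d$ and $(P_w) \in \prod_w X(E_w)$, orthogonal to $\Br_1 X_E$, such that $\sum_{w|v} {\rm N}_{E_w/K_v}(P_w) = z_v$ in $\CH_0(X_{K_v})$ for all $v$.
\end{step}

\begin{proof}[Proof of Step \ref{s2-cycles}]
Take $v_0 \notin D$ that splits completely in $K'$. By weak approximation and Krasner's lemma, there is a separable extension $E/K$ of degree $d$ such that $E \otimes_K K_v \simeq E_v$ for $v \in D$ and $E \otimes_K K_{v_0}$ is a field. The condition at $v_0$ implies $E \cap K' = K$. By (\ref{e-HS}) for $K$ and $E$, the group $\Br_1 X_E$ is generated by $\Br E$ and $\Br_1 X$.

For $w$ over $v \in D$, let $P_w$ be given by $\Spec E_v \to X$. For the other places, take any $P_w \in X(E_w)$. The required equality holds for $v \notin D$ as well, by comparing degrees. For $A \in \Br_1 X$, we get $\sum_w \inv_w A(P_w) = \sum_v \inv_v A(z_v)=0$.
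\end{proof}

For $w$ over $D$, take a very free curve $R$ over $E_w$ with $R(0) = P_w$, by (B). On the space of curves sending $\infty$ to $R(\infty)$, evaluation at $0$ is smooth at $R$. By Subsection \ref{ss-nota}(\ref{n-ift}), there is $\epsilon>0$ such that every point over a finite extension of $E_w$, at distance $<\epsilon$ from $P_w$, is rationally equivalent to $P_w$ over that extension.

Apply Theorem \ref{t-points} to $X_E$, with this $\epsilon$ and the places over $D$. For $r \gg 0$, we get a point over the constant field extension of $E$ of degree $r$. Let $y_r \in \CH_0(X)$ be its norm, which has degree $rd$. For $v \in D$, its image in $\CH_0(X_{K_v})$ is $rz_v$ by the choice of $\epsilon$. For $v \notin D$, the same holds by $A_0(X_{K_v})=0$. Hence $z := y_{r+1} - y_r$ is as required.
\end{proof}

\begin{cor}\label{c-E}
The complex (\ref{e-E}) is exact, where $n$ runs over all positive integers.
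\end{cor}

\begin{proof}
By Lemma \ref{l-basic}(3), $A_0(X_{K_v})$ has finite exponent. Hence $\CH_0(X_{K_v})$ is the subgroup of $\varprojlim_n \CH_0(X_{K_v})/n$ consisting of the elements whose degree lies in $\Z \subset \widehat\Z$. Let $(z_v)$ be in the kernel of the second map of (\ref{e-E}). As it is orthogonal to $\Br K$, the $z_v$ have a common degree in $\widehat\Z$. After subtracting a $\widehat\Z$-multiple of a closed point of $X$, we may assume that this degree is an integer. Then Theorem \ref{t-cycles} applies.
\end{proof}

\end{document}
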